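\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\UN}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
\newcommand{\br}{\mathbf r}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
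\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sw}{\mathsf w}
\newcommand{\ep}{\varepsilon}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\DV}{div}

\begin{document}
\title[Multi-solitons in all dimensions]{Multi-solitons with any speeds for the energy critical wave equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pure multi-solitons of the focusing energy critical wave equation, for any finite set of distinct speeds and in every dimension $d\geq3$. For $d\geq7$, the profiles are arbitrary finite energy steady states. For $d=5,6$, they are arbitrary non-degenerate steady states; this contains the theorem of Martel and Merle on ground states in dimension $5$. For $d=4$ and $d=3$, the profiles are ground states with scales of order $(\log t)^{-\nu}$ and $t^{-2\nu}$ respectively, where $\nu$ is obtained from the speeds through an explicit eigenvalue problem. In dimension $4$ the value $\nu=0$ occurs, which disproves a non-existence conjecture.
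\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing energy critical wave equation in dimension $d\geq3$,
\begin{equation}\label{eq:NW}
\partial_t^2u-\Delta u=f(u),\qquad f(u)=|u|^{p-1}u,\quad p=\frac{d+2}{d-2},\quad (t,x)\in\RR\times\RR^d.
\end{equation}
Solutions are those given by the Cauchy theory in $\cE=\dot H^1\times L^2$ (see \cite{KM,BCLPZ}). We write $\vec u=(u,\partial_tu)$ and denote by $\|\cdot\|$ the norm of $\cE$. A \emph{steady state} is a nonzero $Q\in\dot H^1(\RR^d)$ such that $-\Delta Q=f(Q)$. The \emph{ground states} are the translates of
\[
W_q(z)=q\Bigl(|q|^{\frac4{d-2}}+\frac{|z|^2}{d(d-2)}\Bigr)^{-\frac{d-2}2},\quad q\in\RR\setminus\{0\},\qquad W=W_1.
\]
Thus $W_q$ has the sign of $q$ and the scale $|q|^{2/(d-2)}$. There are also sign-changing steady states, of arbitrarily large energy \cite{Di}. As in \cite{DKM}, we call $Q$ \emph{non-degenerate} if the kernel of $-\Delta-f'(Q)$ in $\dot H^1$ is the tangent space at $Q$ of its orbit under the conformal group. Ground states are non-degenerate \cite{Re}, and sign-changing examples are given in \cite{MW}.

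Throughout the paper, we fix $K\geq2$ and distinct speeds $\ell_1,\ldots,\ell_K\in\RR^d$ with $|\ell_k|<1$. Let
\[
\gamma_k=(1-|\ell_k|^2)^{-\frac12},\qquad z_k(t,x)=x-\ell_kt+\frac{\gamma_k^2}{1+\gamma_k}\bigl(\ell_k\cdot(x-\ell_kt)\bigr)\ell_k .
\]
For a function $Q$ on $\RR^d$, set
\[
[Q]_k=\bigl(Q(z_k),-\ell_k\cdot\nabla_x(Q(z_k))\bigr).
\]
If $Q$ is a steady state, then $Q(z_k)$ is a soliton of \eqref{eq:NW} with speed $\ell_k$, and $[Q]_k$ is its Cauchy data at time $t$. Our first result covers all dimensions $d\geq5$.

\begin{theorem}[Any profiles and any speeds, $d\geq5$]\label{th:1}
Let $d\geq5$ and let $Q_1,\ldots,Q_K$ be steady states. If $d\in\{5,6\}$, assume that they are non-degenerate. Then \eqref{eq:NW} has a solution $u$ on some interval $[T_0,+\infty)$ such that
\[
\Bigl\|\vec u(t)-\sum_k[Q_k]_k\Bigr\|\lesssim t^{-\min(d-4,\frac{d-2}2)}.
\]
\end{theorem}

Signs, scales and translations are included in the choice of the $Q_k$. Hence the existence theorem of Martel and Merle \cite[Theorem 1]{MM3} is the case of ground states with $d=5$.

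In dimensions $4$ and $3$, the interactions drive the scales. For $k\neq m$, define the relative rapidity $\theta_{km}>0$ by $\cosh\theta_{km}=\gamma_k\gamma_m(1-\ell_k\cdot\ell_m)$.

\begin{theorem}[Logarithmic scales, $d=4$]\label{th:2}
Let $d=4$, and let $\bA$ be the symmetric matrix with $\bA_{kk}=0$ and $\bA_{km}=2/\sinh^2\theta_{km}$ for $k\neq m$. Let $q^\infty\in(\RR\setminus\{0\})^K$ and $\nu\in\RR$ satisfy $\bA q^\infty=\nu q^\infty$, and let $y_1^\infty,\ldots,y_K^\infty\in\RR^4$. Then \eqref{eq:NW} has a solution $u$ on some interval $[T_0,+\infty)$ such that
\[
\Bigl\|\vec u(t)-\sum_k\bigl[W_{q_k^\infty(\log t)^{-\nu}}(\cdot-y_k^\infty)\bigr]_k\Bigr\|\lesssim(\log t)^{-\frac13}.
\]
\end{theorem}

\begin{theorem}[Polynomial scales, $d=3$]\label{th:3}
Let $d=3$. Let $\nu>0$ and $q^\infty\in(0,+\infty)^K$ satisfy
\begin{equation}\label{eq:nu}
\nu q_k^\infty=\sum_{m\neq k}\frac{e^{-\nu\theta_{km}}}{\sinh\theta_{km}}\,q_m^\infty,\qquad k=1,\ldots,K.
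\end{equation}
Then there exist a solution $u$ of \eqref{eq:NW} on some interval $[T_0,+\infty)$ and functions $y_k$ such that
\[
\Bigl\|\vec u(t)-\sum_k\bigl[W_{q_k^\infty(t/\gamma_k)^{-\nu}}(\cdot-y_k(t))\bigr]_k\Bigr\|\lesssim t^{-\frac12},\qquad|y_k(t)|\lesssim t^{-2\nu}.
\]
\end{theorem}

Both theorems apply to every set of speeds. Indeed, $\bA$ has a positive eigenvector by the Perron--Frobenius theorem. Likewise, the Perron root of the matrix in \eqref{eq:nu} is a positive, continuous, decreasing function of $\nu\geq0$, so it equals $\nu$ for exactly one $\nu>0$.

It was conjectured in \cite[\S1.2]{MM1} that, in dimensions $3$ and $4$, no solution converges to a sum of $K\geq2$ traveling ground states with fixed parameters. This fails for $d=4$ and $K=4$.

\begin{corollary}\label{co:1}
For $d=4$, there exist four distinct speeds and signs $\epsilon_k\in\{\pm1\}$ such that, for any $y_k^\infty\in\RR^4$, some solution satisfies $\|\vec u(t)-\sum_k[\epsilon_kW(\cdot-y_k^\infty)]_k\|\to0$ as $t\to+\infty$.
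\end{corollary}

\begin{proof}
Take the speeds $(\pm\frac12,\pm s,0,0)$ with $0<s\leq\frac12$, and let $\epsilon_k$ be the sign of the first coordinate of $\ell_k$. Let $\alpha_1,\alpha_2,\alpha_3$ be the entries of $\bA$ for two speeds that differ in the second coordinate only, in the first only, and in both. Then $(\epsilon_k)_k$ is an eigenvector of $\bA$ with eigenvalue $\alpha_1-\alpha_2-\alpha_3$. This number tends to $+\infty$ as $s\to0$ and equals $-\alpha_3<0$ at $s=\frac12$. It therefore vanishes for some $s$, and Theorem \ref{th:2} applies with $\nu=0$.
\end{proof}

The earlier constructions of multi-solitons with distinct speeds for \eqref{eq:NW} are the following.
\begin{itemize}
\item For ground states and $d=5$, Martel and Merle treated two solitons or collinear speeds in \cite{MM1}, Yuan treated small speeds in \cite{Yu1}, and arbitrary speeds were reached in \cite{MM3}. The extension to $d\geq6$ is stated as an expectation in \cite{MM1,MM3}. For inelasticity and classification, see \cite{MM2,MM3,MM4}.
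\item For sign-changing states, Yuan treated collinear speeds and non-degenerate states with additional decay when $d=5$ \cite{Yu2}, and one specific state with additional decay when $d=4$ \cite{Yu3}.
\item For $d=3$, Kadar \cite{Ka1} constructed multi-solitons with convergent scales and logarithmically corrected paths. They carry no radiation, but require a cancellation condition on the configuration. For general speeds, the solutions of \cite{Ka1} include a radiation term.
\end{itemize}
Scales driven by the interactions are known for bubbles at fixed points, by Jendrej and Martel \cite{JM} for $d=5$ and by Gu, Jendrej and Zhao \cite{GJZ} for $d=4$. The closest relative of Theorem \ref{th:3} is Kadar's construction \cite{Ka2} of \emph{finite time} singularities for $d=3$ from several moving solitons with power law scales.

\begin{remark}[Origin of the arguments]
The scheme by backward estimates and compactness is due to Merle \cite{Me} and Martel \cite{Ma}, and the topological treatment of unstable modes comes from \cite{CMM}. From \cite{MM3} we take the idea of using the multiplier $t\partial_t+x\cdot\nabla+\frac{d-1}2$ between the solitons, joined to their own energies by slowly varying cut-offs. For $d=3$ we add a virial correction, a device of Rapha\"el and Szeftel \cite{RS} and Jendrej \cite{Je}. The requirement that the regular part of the field vanish at each soliton also underlies the expansions of \cite{Ka1}.

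Three further points make the extension possible. First, our functional is defined on $\cE$, without weights, and it loses a factor $t^\kappa$ with $\kappa<2$. Second, it is built around an approximate solution which is not modulated, so that no derivative of the parameters enters its variation. Third, the parameters are recovered afterwards, from local conservation laws and explicit test functions.
\end{remark}

\begin{remark}[Scope]
We do not prove that the eigenvalue conditions in Theorems \ref{th:2} and \ref{th:3} are necessary, nor that non-degeneracy is needed for $d=5,6$. In Theorem \ref{th:3}, the signs and the translations are not free. The behavior of the solutions for $t<T_0$ is not studied.
\end{remark}

\subsection*{Notation}
Let $\Box=\partial_t^2-\Delta$, $\Lambda=\frac{d-2}2+z\cdot\nabla_z$, $F(u)=\frac{|u|^{p+1}}{p+1}$, $\cJ(Q)=\int(\frac12|\nabla Q|^2-F(Q))dz$, and
\[
G(U,w)=F(U+w)-F(U)-f(U)w,\qquad N(U,w)=\partial_UG=f(U+w)-f(U)-f'(U)w.
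\]
We have
\begin{equation}\label{eq:GN}
|G|\lesssim|U|^{p-1}w^2+|w|^{p+1},\qquad|N|\lesssim|w|^p+\UN_{d\leq5}|U|^{p-2}w^2.
\end{equation}

Set $b_k=\gamma_k\ell_k$, $\rho_k=|z_k|$ and $\tau_k=\gamma_k(t-\ell_k\cdot x)=t/\gamma_k-\ell_k\cdot z_k$. Then $(\tau_k,z_k)$ are Lorentz coordinates, and for $m\neq k$,
\begin{equation}\label{eq:line}
\tau_m=t/\gamma_m,\quad\tau_k=\tau_m\cosh\theta_{km},\quad\rho_k=\tau_m\sinh\theta_{km}\qquad\mbox{on the line $x=\ell_mt$}.
\end{equation}
A function of $z$ carrying the index $k$ is evaluated at $z_k$, and we drop the index when it is clear. Near a soliton we mostly use the variables $(t,z)$. The time derivative at fixed $z$, also denoted by a dot, is $D=\partial_t+\ell\cdot\nabla_x$. Moreover,
\[
dz=\gamma\,dx,\qquad\ell\cdot\nabla_x=b\cdot\nabla_z,\qquad\Box=D^2-2b\cdot\nabla_zD-\Delta_z.
\]
The bracket $\langle\cdot,\cdot\rangle$ refers to $L^2(dz)$, while $\int$ is taken with respect to $dx$ by default. For $\vec v=(v,v_1)$ and $\Omega\subset\RR^d$, we write $D\vec v=v_1+\ell\cdot\nabla_xv$, $\bar D\vec v=v_1-\ell\cdot\nabla_xv$ and
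\[
\|\vec v\|_\Omega=\Bigl\||\nabla v|+|v_1|+\sum_k\frac{|v|}{\rho_k}\Bigr\|_{L^2(\Omega)}+\|v\|_{L^{p+1}(\Omega)}.
\]
By the Hardy and Sobolev inequalities, $\|\vec v\|_\Omega\lesssim\|\vec v\|$.

Fix $\bar\ell\in(\max_k|\ell_k|,1)$. Fix $\sigma>0$ so small that the sets $\{\rho_k\leq4\sigma t\}$ are disjoint and that $|x|\leq\bar\ell t$ and $\tau_k\geq t/(2\gamma_k)$ on the $k$th one. Let $B_k=\{\rho_k\leq2\sigma t\}$ and $\chi_k=\chi(\rho_k/(\sigma t))$, where $\chi$ is a smooth cut-off equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$.

The three theorems are proved together, with the following choices:
\[
\begin{array}{c|cccc}
&d\geq7&d=5,6&d=4&d=3\\\hline
\lambda(t)&1&1&(\log t)^{-\nu}&t^{-2\nu}\\
a(t)&1&t^{-(d-4)/2}&(\log t)^{-1/2}&t^{-1/2}\\
\beta&0&0&0&2\nu
\end{array}
\]
We put $y_k^\infty=0$ if $d\neq4$, and
\[
\omega_k=\frac{\lambda^{\frac{d-2}2}}{(\lambda+|z_k-y_k^\infty|)^{d-2}},\qquad h=\frac{\lambda^{\frac{d-2}2}}{t^{d-2}},\qquad\delta=\Bigl(\frac\lambda t\Bigr)^{\frac{d-2}2},\qquad\Theta=a\delta.
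\]
At distance $t$ from its center, a soliton has pointwise size $h$ and energy norm $\delta$. The remainder will have size $\Theta$. In all cases, $\Theta\leq\delta$ and $\delta^2=o(\Theta)$. We also define
\[
Z_k=\Lambda+(b_k\cdot z_k)D_k,\qquad M_k=tD_k-\beta Z_k,
\]
where $\Lambda$ acts at fixed $t$. In the coordinates $(\tau,z)$, one has $M_k=(\tau+\ell\cdot z)\partial_\tau-\beta\Lambda$.

We use a large constant $C_0$ and a large time $T_0$, which is chosen last. Constants in $\lesssim$ and $O$ do not depend on $C_0$, while those in $\lesssim_*$ and $O_*$ may. The symbol $o$ refers to $t\to+\infty$, all constants being fixed. Every estimate is for $t\geq T_0$ and is uniform in the solution and in its interval of definition.

\section{Soliton interactions}

\subsection{Linearized equation}\label{s:lin}
Let $Q$ be a steady state and $L=-\Delta-f'(Q)$. By stereographic projection and elliptic regularity \cite{Tr}, $Q$ and the elements of $\ker L\subset\dot H^1$ correspond to $C^2$ functions on the sphere. Their derivatives of order $j\leq2$ are therefore $O((1+|z|)^{2-d-j})$. If $Q$ is non-degenerate, the action of the conformal group gives a family of steady states $Q^\bn$, for $\bn$ near $0$ in $\RR^{\dim\ker L}$. This family is $C^1$ in $\dot H^1$, the derivatives $\partial_{\bn_i}Q^\bn|_{\bn=0}$ form a basis of $\ker L$, and
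\begin{equation}\label{eq:Qn}
\cJ(Q^\bn)=\cJ(Q),\qquad|\nabla^j(Q^\bn-Q)|\lesssim|\bn|(1+|z|)^{2-d-j},\quad j=0,1.
\end{equation}

In the variables $(t,z)$, the equation linearized at $Q$ is $\dot\bv=\cA\bv$, where
\[
\bv=(v,\tilde v),\qquad\cA\bv=(\tilde v,\,2b\cdot\nabla\tilde v-Lv).
\]
The operator $\cA$ is skew-symmetric for the form $H(\bv,\bv')=\langle Lv,v'\rangle+\langle\tilde v,\tilde v'\rangle$. This form is a compact perturbation of the scalar product of $\cE$, with kernel $\cZ=\ker L\times\{0\}$.

Write the negative eigenvalues of $L$ as $-\gamma^2\mu_j^2$, with $\mu_j>0$ and $1\leq j\leq J$, and let $Y_j$ be orthonormal eigenfunctions. With their first two derivatives, they are $O(e^{-\mu|z|})$ for all $\mu<\gamma\mu_j$. Since $|b|<\gamma$, the functions $Y_j^\pm=e^{\mp\mu_jb\cdot z}Y_j$ still decay exponentially. Since $e^{\pm\gamma\mu_j\tau}Y_j=e^{\pm\mu_jt}Y_j^\pm$ solves the linearized equation, we have
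\[
\cA\mathbf Y_j^\pm=\pm\mu_j\mathbf Y_j^\pm,\qquad\mathbf Y_j^\pm=(Y_j^\pm,\pm\mu_jY_j^\pm).
\]
Let $\cY^\pm$ be the span of the $\mathbf Y_j^\pm$ and let $\xi_j^\pm(\bv)=H(\bv,\mathbf Y_j^\pm)$. The forms $\xi_j^\pm$ are integrals against $C^1$ functions which decay exponentially, as do their gradients. They vanish on $\cZ$, and $\xi_j^\pm(\cA\bv)=\mp\mu_j\xi_j^\pm(\bv)$. The next lemma is a variant of the coercivity results in \cite{CM,Yu2}.

\begin{lemma}\label{le:lin}
On $\cY^-$, the map $\xi^-$ vanishes and $\xi^+$ is an isomorphism onto $\RR^J$. If $\sa$ is a continuous linear map of finite rank on $\cE$ which is injective on $\cZ$, then for some $c,C>0$,
\[
H(\bv,\bv)\geq c\|\bv\|^2-C\bigl(|\xi^+(\bv)|^2+|\xi^-(\bv)|^2+|\sa(\bv)|^2\bigr).
\]
\end{lemma}

\begin{proof}
By skew-symmetry, $H$ vanishes on $\cY^+\times\cY^+$ and on $\cY^-\times\cY^-$. Eigenvectors with distinct eigenvalues are independent, so $\dim\cY^\pm=J$ and the sum $\cY^+\oplus\cY^-\oplus\cZ$ is direct.

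Suppose that $\xi^+(\bv)=\xi^-(\bv)=0$ and $H(\bv,\bv)\leq0$. Then $H$ is nonpositive on $\cY^++\cZ+\RR\bv$. Such a subspace has dimension at most $J+\dim\cZ$, so $\bv\in\cY^+\oplus\cZ$. In the same way, $\bv\in\cY^-\oplus\cZ$, and thus $\bv\in\cZ$. Applied to $\bv\in\cY^-$, this gives the first claim. It also shows that $H$ is positive definite on $\{\xi^\pm=0,\ \sa=0\}$. By compactness of the perturbation, $H$ is coercive on this subspace of finite codimension, and the inequality follows.
\end{proof}

\subsection{Approximate multi-soliton}\label{s:U}
We define steady states $Q_k$ and a function $U$, and we set
\[
\vec U=(U,\partial_tU),\qquad\vec V=\vec U-\sum_k[Q_k]_k,\qquad R=\Box U-f(U).
\]

\emph{For $d\geq5$}, the $Q_k$ are those of Theorem \ref{th:1} and $U=\sum_kQ_k$.

\emph{For $d=4$}, we work on a window $[t_0,t_0\log t_0]$. Given $q^0\in\RR^K$ with $|q_k^0|\sim\lambda(t_0)$, let
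\[
Q_k=W_{q_k^0}(\cdot-y_k^\infty),\qquad U=\sum_k\Bigl(Q_k-h_k(t,q^0)\,\chi\Bigl(\frac{4\log\rho_k}{\log t_0}\Bigr)\Bigr),\qquad h_k(t,q)=\frac{4\gamma_k^2}{t^2}(\bA q)_k.
\]
The number $h_k$ is the field produced at the $k$th soliton by the others. Indeed, $W_q\sim8q|z|^{-2}$ at infinity, so by \eqref{eq:line}, for $|q_m|\sim\lambda$ and bounded $y_m$,
\begin{equation}\label{eq:hk}
\sum_{m\neq k}W_{q_m}(z_m-y_m)=h_k(t,q)+O\bigl(ht^{-1}(1+\lambda+\rho_k)\bigr)\qquad\mbox{on $B_k$}.
\end{equation}

\emph{For $d=3$}, let $\bar q_k(\tau)=q_k^\infty\tau^{-\nu}$, $Q_k=Q_k(t)=W_{\bar q_k(t/\gamma_k)}$, and
\[
\Phi=\sqrt3\sum_k\frac{\bar q_k(\tau_k+\rho_k)}{\rho_k},\qquad U=\Phi+\sum_k\chi_k\Bigl(W_{\bar q_k(\tau_k)}(z_k)-\sqrt3\,\frac{\bar q_k(\tau_k)}{\rho_k}\Bigr).
\]
Note that $\tau_k+\rho_k\sim t+|x|$. The function $\Phi$ is the advanced field of $K$ point sources. In this dimension we also set $U_k^\sharp=-\beta t^{-1}(b_k\cdot z_k)\Lambda Q_k$, so that $|U_k^\sharp|\lesssim h$.

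\begin{lemma}\label{le:U}
We have $t\|R\|_{L^2}\lesssim\Theta$ and $|U|\lesssim\sum_k\omega_k$. For each $s>0$ and $t$ large, we have $t|\nabla_{t,x}U|\leq C_s\sum_k\omega_k$ where $\min_k\rho_k\geq st$. Moreover:
\begin{itemize}
\item If $d\geq4$, then $\|\vec V\|=o(\Theta)$ and
\begin{equation}\label{eq:U4}
|U-Q_k|+|M_kU|\lesssim h\qquad\mbox{on $B_k$}.
\end{equation}
\item If $d=3$, then $\|\vec V\|\lesssim\delta$ and, on $B_k$,
\begin{gather}
|V|+(\lambda+\rho_k)(|\nabla V|+|V_1|)\lesssim h,\label{eq:V3}\\
|U-Q_k-U_k^\sharp|+|M_kU+U_k^\sharp|\lesssim h\rho_k/t.\label{eq:U3}
\end{gather}
On $B_k$, the pair $(\nabla V,V_1)$ is an even function of $z_k$ up to $O(h/t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Outside $\cup_kB_k$ we have $|R|\lesssim\sum_k\omega_k^p$, which contributes $O(\delta^p)=O(\Theta)$ to $t\|R\|_{L^2}$. In this region, the bounds on $U$ and $\vec V$ are read from the definitions. We now work on $B_k$.

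Let $d\geq5$. Then $\vec V=0$, and \eqref{eq:U4} holds because $D_kQ_k=0$. Thus $|R|\lesssim h(1+\rho_k)^{-4}$. The norm of $(1+\rho_k)^{-4}$ in $L^2(B_k)$ is $O(1)$ for $d=5,6$ and is always $O(t^{(d-4)/2})$. This gives the bound on $R$.

Let $d=4$. The derivatives of order $j=1,2$ of the logarithmic cut-off are $O(\rho_k^{-j}/\log t)$ and are supported in $\{t_0^{1/4}\leq\rho_k\leq t_0^{1/2}\}$. Hence \eqref{eq:U4} holds, $\|\vec V\|\lesssim ht^{1/2}$ and $\|\Box V\|_{L^2}\lesssim h(\log t)^{-1/2}$. Next,
\[
\Bigl|f(U)-\sum_mf(Q_m)\Bigr|\lesssim\omega_k^2|U-Q_k|+h^3.
\]
By \eqref{eq:hk}, $|U-Q_k|\lesssim ht^{-1/2}$ for $\rho_k\leq t_0^{1/4}$. Also $\|\omega_k^2\|_{L^2}\lesssim1$ and $\|\omega_k^2\|_{L^2(\rho_k\geq t_0^{1/4})}\lesssim\lambda^2t_0^{-1/2}$. So the right-hand side is $O(ht^{-1/3})$ in $L^2(B_k)$. Since $th=\delta$, we get $t\|R\|_{L^2}\lesssim\Theta$.

Let $d=3$. The function $\Phi_k=\Phi-\sqrt3\bar q_k(\tau_k)/\rho_k$ is homogeneous of degree $-1-\nu$ in $(t,x)$ and locally Lipschitz on the cone $\{\rho_k\leq2\sigma t\}$. By \eqref{eq:line} and \eqref{eq:nu}, its value at $\rho_k=0$ is
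\[
\sqrt3\Bigl(\bar q_k'(\tau)+\sum_{m\neq k}\frac{\bar q_m(e^{\theta_{km}}\tau)}{\tau\sinh\theta_{km}}\Bigr)=0.
\]
Hence $|\nabla_{t,x}\Phi_k|\lesssim h/t$ and, using Euler's identity, $|\Phi_k|+|M_k\Phi_k|\lesssim h\rho_k/t$. Where $\chi_k=1$, we have $U=W_{\bar q_k(\tau)}+\Phi_k$. Furthermore,
\[
\partial_\tau W_{\bar q_k(\tau)}=\frac\beta\tau\Lambda W_{\bar q_k(\tau)},\qquad M_kW_{\bar q_k(\tau)}=\frac\beta\tau(\ell\cdot z)\Lambda W_{\bar q_k(\tau)}.
\]
We expand $W_{\bar q_k(\tau)}$ and its first derivatives in $\tau$ around $t/\gamma$, using $\tau-t/\gamma=-\ell\cdot z$ and $\rho_k\omega_k\lesssim th$. This gives \eqref{eq:V3}, \eqref{eq:U3} and the parity statement. Where $\rho_k\sim t$, these three claims follow from the sizes of the terms. The bound on $\|\vec V\|$ is then a consequence of \eqref{eq:V3}.

Finally, $\Gamma_k=W_{\bar q_k(\tau)}-\sqrt3\bar q_k(\tau)/\rho_k$ satisfies $|\partial_\tau^j\Gamma_k|\lesssim t^{-j}\lambda^{5/2}\rho_k^{-1}(\lambda+\rho_k)^{-2}$. The Dirac masses in $\Box\Phi$ and $\Box\Gamma_k$ cancel. So, where $\chi_k=1$,
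\[
|R|\leq|\partial_\tau^2\Gamma_k|+|f(U)-f(W_{\bar q_k(\tau)})|\lesssim|\partial_\tau^2\Gamma_k|+\omega_k^4h\rho_k/t,
\]
which is $O(\lambda/t^2)$ in $L^2$. On the rest of $B_k$, $|R|\lesssim h^5$. Therefore
\begin{equation}\label{eq:R3}
t\|R\|_{L^2}\lesssim\delta^2\qquad\mbox{if $d=3$},
\end{equation}
which is better than claimed.
\end{proof}

\subsection{Modulation}\label{s:mod}
To a solution $u$ we associate steady states $P_k=P_k(t)$ of the form
\[
P_k=Q_k\quad(d\geq7),\qquad P_k=Q_k^{\bn_k}\quad(d=5,6),\qquad P_k=W_{q_k}(\cdot-y_k)\quad(d=3,4).
\]
Let $\lambda_k=|q_k|^{2/(d-2)}$ if $d\leq4$, and $(\lambda_k,y_k)=(1,0)$ if $d\geq5$. Viewing $v$ and $D_k\vec v$ as functions of $z_k$, define
\[
\cR_k\vec v=\bigl(\lambda_k^{\frac{d-2}2}v,\ \lambda_k^{\frac d2}D_k\vec v\bigr)(y_k+\lambda_k\,\cdot\,),\qquad\vec e_k=\vec u-[P_k]_k.
\]
For each $k$ we apply \S\ref{s:lin} with $b=b_k$, and with $Q=Q_k$ if $d\geq5$, $Q=W$ if $d\leq4$. We write $\xi_k^\pm(t)=\xi^\pm(\cR_k\vec e_k)$ and $\xi^\pm(t)=(\xi_k^\pm(t))_k$. The map $\sa$ of Lemma \ref{le:lin} is chosen as follows.

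If $d\leq6$, then $\sa(\bv)=(\langle v,\Xi_i\rangle)_i$, where the $\Xi_i\in C_c^\infty$ are dual to a basis of $\ker L$. The parameters of $P_k$ are fixed by the condition $\sa(\cR_k\vec e_k)=0$. By the implicit function theorem, they are locally unique, $C^1$ in time and continuous in the data, as long as $\cR_k\vec e_k$ remains small on a large ball and $\bn_k$ remains small.

If $d\geq7$, there is no parameter. For $\psi$ in a basis of $\ker L$, let
\begin{equation}\label{eq:ab}
\sfb_\psi(\bv)=\langle\tilde v-2b\cdot\nabla v,\psi\rangle,\qquad\sa_\psi(\bv)=\langle v,\psi\rangle+\langle\tilde v-2b\cdot\nabla v,(b\cdot z)\psi\rangle.
\end{equation}
These forms are continuous on $\cE$, because $\psi\in L^{2d/(d+2)}$ and $|z|\psi\in L^2$ when $d\geq7$. Since $\sa_\psi(\psi,0)=\gamma^2\langle\psi,\psi\rangle$ for all $\psi\in\ker L$, the map $\sa=(\sa_\psi)_\psi$ is injective on $\cZ$. We write $\sa_k(t)=\sa(\cR_k\vec e_k)$ and $\sfb_k(t)=\sfb(\cR_k\vec e_k)$.

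In all dimensions, the remainder is
\[
\vec\ep=\vec u-\sum_k[P_k]_k-\UN_{d=3}\vec V,\qquad\cN=\|\vec\ep\|.
\]

\subsection{Bootstrap estimates}
If $d=4$, fix $\varsigma\in(\frac13,\frac12)$ such that $\nu+\varsigma$ is not an eigenvalue of $\bA$. The bootstrap assumptions are
\begin{equation}\label{eq:BS}
\begin{aligned}
&\cN\leq C_0\Theta,\quad|\xi^\pm|\leq\Theta&&\mbox{for all $d$},\\
&|\sa_k|\leq\Theta&&\mbox{if $d\geq7$},\\
&|\bn_k|\leq a&&\mbox{if $d=5,6$},\\
&|q/\lambda-q^\infty|\leq3(\log t)^{-\varsigma},\quad|y_k-y_k^\infty|\leq t^{-\frac12}&&\mbox{if $d=4$},\\
&|q_k-\bar q_k(t/\gamma_k)|\leq q_k^\infty(t/\gamma_k)^{-\nu-\frac12},\quad|y_k|\leq C_0\lambda&&\mbox{if $d=3$}.
\end{aligned}
\end{equation}
Write $\vec e_k=\vec\ep+\vec\Sigma_k$, so that $\vec\Sigma_k$ consists of the other solitons and, if $d=3$, of $\vec V$. Under \eqref{eq:BS},
\begin{equation}\label{eq:Si}
\|\vec\Sigma_k\|\lesssim1,\qquad|\Sigma_k|+(\lambda+\rho_k)(|\nabla\Sigma_k|+|\Sigma_{k,1}|)\lesssim h\quad\mbox{on $B_k$}.
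\end{equation}

\begin{lemma}\label{le:mod}
Under \eqref{eq:BS}, the parameters satisfy $|\dot\bn_k|+|\dot\lambda_k|+|\dot y_k|\lesssim_*\Theta$, and
\begin{gather}
\lambda_k\dot\xi_{k,j}^\pm=\mp\mu_{k,j}\xi_{k,j}^\pm+o(\Theta),\label{eq:xi}\\
|\xi^\pm(\cR_k\vec\ep)|+|\sa(\cR_k\vec\ep)|\lesssim\Theta.\label{eq:or}
\end{gather}
If $d\geq7$, then $\sa(\cR_k\vec\Sigma_k)=O(t^{4-d})=o(\Theta)$ and $\sfb(\cR_k\vec\Sigma_k)=O(t^{3-d})=o(\Theta/t)$.
\end{lemma}

\begin{proof}
The last claim follows from the bound
\[
\int(1+\rho_k)^{-r}(1+\rho_m)^{-s}\lesssim t^{d-r-s}\qquad\mbox{for $k\neq m$ and $r,s<d<r+s$}.
\]
By \eqref{eq:Si}, both components of $\cR_k\vec\Sigma_k$ are $O(\delta^2)$ on a ball with radius of order $t/\lambda$. These two facts and \eqref{eq:BS} give \eqref{eq:or}. We also see that $\mathbf e=(\mathsf e,\tilde{\mathsf e})=\cR_k\vec e_k$ is $O_*(\Theta)$ in $L^{p+1}\times L^2$ with any weight $e^{-c|z|}$.

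Let $\mathsf P$ be the first component of $\cR_k[P_k]$. Subtracting the equation of $P_k$ from that of $u$, we get
\[
\lambda_k\dot{\mathbf e}=\cA\mathbf e+\bigl(0,f(\mathsf P+\mathsf e)-f(\mathsf P)-f'(Q)\mathsf e\bigr)-\lambda_k\cR_k[\dot P_k]+\dot\lambda_k\bigl(\Lambda\mathsf e,(\Lambda+1)\tilde{\mathsf e}\bigr)+\dot y_k\cdot\nabla\mathbf e.
\]
For $d\leq4$, the third term is $\pm(\dot\lambda_k\Lambda W+\dot y_k\cdot\nabla W,0)\in\cZ$. For $d=5,6$, it is within $o(|\dot\bn_k|)$ of $-(\dot\bn_k\cdot\partial_\bn Q^\bn|_{\bn=0},0)\in\cZ$. Testing the first component against the $\Xi_i$ gives the bound on the derivatives of the parameters. We then apply $\xi_j^\pm$, moving derivatives onto the test functions. The first term gives $\mp\mu_j\xi_j^\pm$. The second gives $o(\Theta)$, since $p>1$ and $f'(\mathsf P)-f'(Q)=o(1)$ in $L^{d/2}$. The third gives $o(\Theta)$, since $\xi_j^\pm$ vanishes on $\cZ$. The last two give $O_*(\Theta^2)$.
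\end{proof}

\section{Energy estimates}

The aim of this section is the following result.

\begin{proposition}\label{pr:en}
There exists $\kappa\in(1,2)$ with the following property. Suppose that \eqref{eq:BS} holds on $[t_0,t_1]$. If $d=4$, suppose also that $t_1\leq t_0\log t_0$ and that $|q(t)-q(t_0)|\leq a\lambda$ on $[t_0,t_1]$. Then
\[
\cN(t_0)^2\lesssim(t_1/t_0)^\kappa\cN(t_1)^2+\Theta(t_0)^2.
\]
\end{proposition}

We use the function $U$ of \S\ref{s:U}, with $q^0=q(t_0)$ if $d=4$. Let $w=u-U$ and $g_k=P_k-Q_k$. Then
\begin{equation}\label{eq:w}
\Box w=f(U+w)-f(U)-R,\qquad\vec w=\sum_k[g_k]_k+\vec\ep-\UN_{d=4}\vec V.
\end{equation}
If $d=4$, then $\|\vec V\|=o(\Theta)$, and in this section we absorb $-\vec V$ into $\vec\ep$. By the assumptions and \eqref{eq:Qn},
\begin{equation}\label{eq:g}
|g_k|+(\lambda+|z_k-y_k^\infty|)|\nabla g_k|\lesssim a\omega_k+\UN_{d=3}\,O_*\Bigl(\frac{\lambda\omega_k}{\lambda+\rho_k}\Bigr).
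\end{equation}
If $d=3$, then $\lambda=t\delta^2=o(t\Theta)$, and \eqref{eq:g} gives
\begin{equation}\label{eq:g3}
\bigl\||g_k|+\rho_k|\nabla g_k|\bigr\|_{L^2(B_k)}\lesssim a\sqrt{\lambda t}+O_*(\lambda)\lesssim t\Theta.
\end{equation}
In this dimension $g_k$ need not be small in $\dot H^1$, since $y_k$ may be comparable to the scale.

\subsection{Multiplier identities}
For an operator $M=X_0\partial_t+X\cdot\nabla+X_*$, let
\[
\cB_M(\vec w)=\int\frac{X_0}2\bigl(w_1^2+|\nabla w|^2\bigr)+w_1(X\cdot\nabla w+X_*w).
\]
Integration by parts gives $\frac d{dt}\cB_M(\vec w)=\int\cK_M(\vec w)+\int(\Box w)Mw$, where
\begin{equation}\label{eq:K}
\begin{aligned}
\cK_M(\vec w)&=\tfrac12(\partial_tX_0-\DV X+2X_*)w_1^2+\tfrac12(\partial_tX_0+\DV X-2X_*)|\nabla w|^2\\
&\quad-\sum_{i,j=1}^d\partial_iX_j\,\partial_iw\,\partial_jw+w_1(\partial_tX-\nabla X_0)\cdot\nabla w+w(w_1\partial_tX_*-\nabla X_*\cdot\nabla w).
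\end{aligned}
\end{equation}
By \eqref{eq:w} and the identity $w\partial_wG+U\partial_UG=(p+1)G$, it follows that
\begin{multline}\label{eq:id}
\frac d{dt}\Bigl(\cB_M(\vec w)-\int X_0G(U,w)\Bigr)=\int\cK_M(\vec w)-\int R\,Mw-\int(MU)N(U,w)\\
+\int\bigl((p+1)X_*-\partial_tX_0-\DV X\bigr)G(U,w).
\end{multline}
No additional regularity of $u$ is needed for \eqref{eq:id}. After substituting $w=u-U$, it is a combination of the weak form of \eqref{eq:NW}, the local conservation laws of energy and momentum, and the identity for $\Box(u^2)$. These hold for the solutions of the Cauchy theory, by the usual regularization.

Fix a smooth, concave, nondecreasing function $\varphi$ on $[0,+\infty)$ such that $\varphi(s)=s$ on $[0,\bar\ell]$ and $\sup\varphi<1$. With $r=|x|$ and $n=\frac{d-1}2$, define
\[
M_0=t\partial_t+t\varphi\Bigl(\frac rt\Bigr)\Bigl(\partial_r+\frac nr\Bigr),\qquad E_k(\vec w)=\frac12(D_k\vec w)^2+\frac12|\nabla_{z_k}w|^2.
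\]

\begin{lemma}\label{le:M}
\textup{(i)} For $1\leq k\leq K$, we have $\cB_{tD_k}(\vec w)=t\int E_k(\vec w)$ and $\cK_{M_k}=E_k(\vec w)+\beta\gamma_k^2(D_k\vec w)^2$. The coefficients of $M_k$ satisfy $X_0=t-\beta b_k\cdot z_k$ and $(p+1)X_*-\partial_tX_0-\DV X=-1$.

\textup{(ii)} We have $\cK_{M_0}=0$ for $r\leq\bar\ell t$. There exists $\kappa_0\in[1,2)$ such that, for all $\vec w\in\cE$,
\[
\cB_{M_0}(\vec w)\sim t\|\vec w\|^2,\qquad\int\cK_{M_0}(\vec w)\geq\frac{1-\kappa_0}t\,\cB_{M_0}(\vec w).
\]
\end{lemma}

\begin{proof}
(i) Note that $E_k=\frac12(w_1^2+|\nabla w|^2)+w_1\ell\cdot\nabla w$. This gives the formula for $\cB_{tD}$ and, by \eqref{eq:K}, $\cK_{tD}=E_k$. With $x'=x-\ell t$, the coefficients of $Z_k$ are
\[
X_0=\gamma^2\ell\cdot x',\qquad X=x'+\gamma^2(\ell\cdot x')\ell,\qquad X_*=\tfrac{d-2}2.
\]
Thus $\partial_tX_0=1-\gamma^2$, $\DV X=d-1+\gamma^2$ and $\nabla X_0=-\partial_tX=\gamma^2\ell$. We find $\cK_{Z_k}=-\gamma^2(D\vec w)^2$ and $\partial_tX_0+\DV X=d=(p+1)X_*$.

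(ii) For $r\leq\bar\ell t$ we have $M_0=t\partial_t+x\cdot\nabla+n$, and \eqref{eq:K} gives $\cK_{M_0}=0$. For the inequalities, we may assume that $w$ is a free wave with smooth, compactly supported data. Then $\sw=r^nw$ solves
\[
\sw_{tt}-\sw_{rr}+r^{-2}\bigl(-\Delta_{\mathbb S^{d-1}}+n(n-1)\bigr)\sw=0.
\]
Let $\sw_\pm=\sw_t\pm\sw_r$, $\Upsilon=r^{-2}(|\nabla_{\mathbb S^{d-1}}\sw|^2+n(n-1)\sw^2)\geq0$ and $s=r/t$. With integrals over $(0,+\infty)\times\mathbb S^{d-1}$ for the product measure, integration by parts gives
\begin{align*}
\frac{\cB_{M_0}}t&=\iint\frac{1+\varphi}4\sw_+^2+\frac{1-\varphi}4\sw_-^2+\frac\Upsilon2,\\
-t\frac d{dt}\Bigl(\frac{\cB_{M_0}}t\Bigr)&=\iint\frac{(1+s)\varphi'}4\sw_+^2+\frac{(1-s)\varphi'}4\sw_-^2+\Bigl(\frac{2\varphi}s-\varphi'\Bigr)\frac\Upsilon2.
\end{align*}
With $\varphi$ replaced by $0$, the first integral is $\frac12\|\vec w\|^2$, whence the equivalence. Since $0\leq\varphi'\leq\varphi/s\leq1$, we have $(1+s)\varphi'\leq1+\varphi$ and $(1-s)\varphi'\leq1-\varphi$. The function $2\varphi/s-\varphi'$ equals $1$ near $0$ and tends to $0$ at infinity. It is everywhere less than $2$, because $\varphi(s)=s$ forces $\varphi'(s)=1$. We take for $\kappa_0$ its maximum.
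\end{proof}

\subsection{Energy functional}
Let $\alpha\in(0,\sigma)$ be small. Choose $s_\alpha\in(0,\alpha)$ and a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,s_\alpha]$, $\vartheta=\frac\pi2$ on $[\alpha,+\infty)$ and $s\vartheta'(s)\leq\alpha$. Set $\zeta_k=\cos\vartheta(\rho_k/t)$ and $\zeta_0=\prod_k\sin\vartheta(\rho_k/t)$. Then
\[
\sum_{k=0}^K\zeta_k^2=1,\qquad\sum_{k=0}^K|\nabla_{t,x}\zeta_k|\lesssim\alpha\UN_\Omega\sum_{m=1}^K\rho_m^{-1},
\]
where $\Omega$ is the complement of the cores $\cC_k=\{\rho_k<s_\alpha t\}$. We define
\[
M=\sum_{k=0}^K\zeta_k^2M_k=X_0\partial_t+X\cdot\nabla+X_*,\qquad\cH=\cB_M(\vec w)-\int X_0G(U,w).
\]
We will compare $\cH/t$ and $\cH'$ with the quantities
\[
\cS_0=\frac1t\cB_{M_0}(\zeta_0\vec w),\qquad\cS_k=\int E_k(\zeta_k\vec w)-G(Q_k,\zeta_kw)\quad(1\leq k\leq K).
\]

\begin{remark}
For $k\geq1$, $\cS_k$ is an exact difference of nonlinear energies. It does not see $g_k$, because $\cJ(P_k)=\cJ(Q_k)$. This is why $U$ need not be modulated. When $d=3$, the term $-\beta Z_k$ makes $M_kU$ small although the soliton shrinks. Its contribution to $\cK_{M_k}$ has the good sign because $\nu>0$.
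\end{remark}

We denote by $\Err$ any quantity bounded in absolute value by $C\alpha\cN^2+C_\alpha\Theta^2$, where $C$ is independent of $\alpha$ and both constants are independent of $C_0$. By \eqref{eq:w} and \eqref{eq:g},
\begin{equation}\label{eq:far}
\|\vec w\|_\Omega+t^{-1}\|Mw\|_{L^2}\leq C\cN+C_\alpha\Theta.
\end{equation}
For the bound on $Mw$ in $\cC_k$, we used $D_k[g_k]_k=0$, and also \eqref{eq:g3} if $d=3$. We first dispose of the nonlinear terms. Let $\tilde G_k(w)=G(Q_k,w)+(\Lambda Q_k)N(Q_k,w)$.

\begin{lemma}\label{le:nl}
The functions $G(U,w)$, $(MU)N(U,w)$, $G(Q_k,\zeta_kw)$ and $\tilde G_k(w)$ are $o(\Theta^2)$ in $L^1(\Omega)$. In $L^1(\cC_k)$,
\begin{align}
G(U,w)+(MU)N(U,w)&=G(Q_k,w)+O(\Theta^2),\label{eq:n1}\\
X_0G(U,w)&=tG(Q_k,w)-\beta(b_k\cdot z_k)\tilde G_k(w)+O(t\Theta^2).\label{eq:n2}
\end{align}
\end{lemma}

\begin{proof}
The functions $U$, $MU$, $Q_k$ and $\Lambda Q_k$ are bounded by $C_\alpha\delta$ in $L^{p+1}(\Omega)$. By \eqref{eq:GN} and \eqref{eq:far}, the norms in $L^1(\Omega)$ are at most a constant times $\delta^{p-1}\Theta^2+\delta\Theta^p$. This is $o(\Theta^2)$, since either $p\geq2$ or $\Theta=\delta$.

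Let $d\geq4$. By \eqref{eq:U4} and \eqref{eq:GN}, it suffices to bound $h\int_{B_k}(|w|^p+\UN_{d\leq5}\omega_k^{p-2}w^2)$. The part coming from $\ep$ is $O(\delta\cN^p+\delta\cN^2)=o(\Theta^2)$. The $g_m$ vanish if $d\geq7$. Otherwise $p\geq2$ and $|g_m|\lesssim a\omega_k$ on $B_k$, so they contribute $O(a^2h\int\omega_k^p)=O(\Theta^2)$.

Let $d=3$. Then $|w|\lesssim_*\omega_k+|\ep|$ on $B_k$. We expand the polynomials $G(\cdot,w)$ and $N(\cdot,w)$ at $Q_k$ and use \eqref{eq:U3}. In \eqref{eq:n1}, the two terms $\pm U_k^\sharp N(Q_k,w)$ cancel. In \eqref{eq:n2}, the term $tU_k^\sharp N(Q_k,w)$ gives the second part of $\tilde G_k$. The remainders, divided by $t$ in the case of \eqref{eq:n2}, are
\[
O_*\Bigl(\frac{h\rho_k}t\bigl(\omega_k^5+|\ep|^5\bigr)+h^2\bigl(\omega_k^4+\ep^4\bigr)\Bigr).
\]
Since $\int\rho_k\omega_k^5\lesssim\lambda^{3/2}$ and $\int\omega_k^4\lesssim\lambda$, their integrals over $B_k$ are $O_*(\delta^4)=o(\Theta^2)$.
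\end{proof}

\subsection{Coercivity of the energy}

\begin{lemma}\label{le:co}
We have $\cH/t=\sum_{k=0}^K\cS_k+\Err$. Moreover, with $c,C>0$ independent of $\alpha$ and $C_0$,
\begin{equation}\label{eq:Sk}
c\|\zeta_k\vec\ep\|^2-C_\alpha\Theta^2\leq\cS_k\leq C\cN^2+C_\alpha\Theta^2,\qquad0\leq k\leq K.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{eq:Sk}.} For $k=0$, use Lemma \ref{le:M} and $\|\zeta_0(\vec w-\vec\ep)\|\leq C_\alpha\Theta$. For $k\geq1$, let $\vec v=\zeta_k\vec w-[g_k]_k$. By \eqref{eq:g}, $\|\vec v-\zeta_k\vec\ep\|\leq C_\alpha\Theta$. We have $Q_k+\zeta_kw=P_k+v$, and $P_k$, $Q_k$ are critical points of $\cJ$ with the same value. Hence
\[
\gamma_k\cS_k=\tfrac12\langle D\vec v,D\vec v\rangle+\cJ(P_k+v)-\cJ(P_k)=\tfrac12H(\cR_k\vec v,\cR_k\vec v)+o(\|\vec v\|^2).
\]
The pair $\cR_k((1-\zeta_k)\vec\ep)$ is $O(\cN)$ in $\cE$ and vanishes on a ball whose radius tends to infinity. So $\xi^\pm$ and $\sa$ are $o(\Theta)$ on this pair. By \eqref{eq:or}, they are at most $C_\alpha\Theta$ on $\cR_k\vec v$, and Lemma \ref{le:lin} gives \eqref{eq:Sk}.

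\emph{Decomposition of $\cH$.} Replacing $\cB_{\zeta_0^2M_0}(\vec w)$ by $\cB_{M_0}(\zeta_0\vec w)$, and $\cB_{\zeta_k^2tD_k}(\vec w)$ by $\cB_{tD_k}(\zeta_k\vec w)$, costs $O(\alpha t\|\vec w\|_\Omega^2)$. By \eqref{eq:far} and Lemma \ref{le:nl},
\[
\cH=t\sum_{k=0}^K\cS_k-\beta\sum_{k=1}^K\cV_k(\vec w)+t\,\Err,\qquad
\cV_k(\vec w)=\int\zeta_k^2\Bigl((b\cdot z)\bigl(E_k(\vec w)-\tilde G_k(w)\bigr)+w_1\Lambda w\Bigr).
\]
It remains to prove that $\cV_k(\vec w)=t\,\Err$ when $d=3$.

\emph{Estimate of $\cV_k([g_k])$.} The function $g=g_k$ solves $-\Delta_zg=f(Q_k+g)-f(Q_k)$. Multiply this equation by $\mathsf m\Lambda g$, where $\mathsf m=\zeta_k^2\,b\cdot z$, and integrate by parts in $z$. We obtain
\[
\int(\nabla_z\mathsf m\cdot\nabla_zg)\Lambda g=\int(z\cdot\nabla_z\mathsf m)\Bigl(\frac12|\nabla_zg|^2-G(Q_k,g)\Bigr)-\int\mathsf m\,(\Lambda Q_k)N(Q_k,g).
\]
The second component of $[g]$ is $-b\cdot\nabla_zg$. So this identity expresses $\cV_k([g])$ through terms containing $\nabla\zeta_k$. These are supported in $\Omega$, and \eqref{eq:g} gives $|\cV_k([g])|\leq C_\alpha t\Theta^2$.

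\emph{Estimate of the difference.} Let $\vec w'=\vec w-[g_k]$ and $\cN'=\|\vec w'\|_{B_k}\lesssim\cN+\Theta$. Since $\rho_k\leq\alpha t$ on the support of $\zeta_k$, the terms of $(b\cdot z)E_k+w_1\Lambda w$ which are quadratic in $\vec w'$ contribute $O(\alpha t(\cN')^2)$. The terms which are bilinear in $\vec w'$ and $g$ contribute $O(t\Theta\cN')$, by \eqref{eq:g3}. Lastly,
\[
\int_{B_k}\rho_k|\tilde G_k(w)-\tilde G_k(g)|\lesssim_*\int_{B_k}\rho_k\bigl(\omega_k^5|w'|+|w'|^6\bigr)\lesssim\lambda\cN'+t(\cN')^6=o(t\Theta^2).
\]
All these quantities are of the form $t\,\Err$.
\end{proof}

\subsection{Variation of the energy}

\begin{lemma}\label{le:va}
We have $\cH'\geq(1-\kappa_0)\cS_0+\sum_{k=1}^K\cS_k+\Err$.
\end{lemma}

\begin{proof}
Write $M=M_0+\sum_{k\geq1}\zeta_k^2(M_k-M_0)$. On $B_k$, the first order coefficients of $M_k-M_0$ are $O(\rho_k)$, its zeroth order coefficient is constant, and $\cK_{M_0}=0$. By \eqref{eq:K}, the terms of $\cK_M$ containing a derivative of $\zeta_k$ therefore have integral $O(\alpha\|\vec w\|_\Omega^2)$. Moreover, $\cK_{M_0}(\vec w)=\cK_{M_0}(\zeta_0\vec w)$ everywhere. Since $\beta\geq0$, Lemma \ref{le:M} gives
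\[
\int\cK_M(\vec w)\geq(1-\kappa_0)\cS_0+\sum_{k=1}^K\int E_k(\zeta_k\vec w)+\Err.
\]
By Lemma \ref{le:U} and \eqref{eq:far}, $\int R\,Mw=\Err$. The coefficient of $G$ in \eqref{eq:id} is bounded and equals $-1$ on the cores. So, by Lemma \ref{le:nl}, the last two terms of \eqref{eq:id} add up to $-\sum_k\int G(Q_k,\zeta_kw)+\Err$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:en}]
Fix $\kappa\in(\kappa_0,2)$. By Lemmas \ref{le:co} and \ref{le:va},
\[
\cH'+(\kappa-1)\frac\cH t\geq(\kappa-\kappa_0)\cS_0+\kappa\sum_{k=1}^K\cS_k+\Err.
\]
Since $\sum_k\zeta_k^2=1$, we have $\sum_{k=0}^K\|\zeta_k\vec\ep\|^2\geq\cN^2$. In view of \eqref{eq:Sk}, we can now fix $\alpha$ small, independently of $C_0$, so that
\[
(t^{\kappa-1}\cH)'\geq-Ct^{\kappa-1}\Theta^2,\qquad c\cN^2-C\Theta^2\leq\cH/t\leq C(\cN^2+\Theta^2).
\]
In each dimension, $\Theta^2$ is a power $t^{-r}$ with $r\geq2>\kappa$, times a power of $\log t$. Hence
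\[
t_1^\kappa\Theta(t_1)^2+\int_{t_0}^{+\infty}t^{\kappa-1}\Theta^2dt\lesssim t_0^\kappa\Theta(t_0)^2,
\]
and integration on $[t_0,t_1]$ finishes the proof.
\end{proof}

\section{Existence}

\subsection{Final data}\label{s:data}
Let $S>T_0$. If $d\neq4$, let $Q_k^S=Q_k(S)$ and $\vec U^S=\vec U(S)$. If $d=4$, split $\RR^K=\mathbb E^+\oplus\mathbb E^-$, where $\mathbb E^+$ and $\mathbb E^-$ are spanned by the eigenvectors of $\bA$ with eigenvalues above and below $\nu+\varsigma$. For $\bc_2\in\mathbb E^+$ with $|\bc_2|\leq2$, let
\[
q^S=\lambda(S)\bigl(q^\infty+(\log S)^{-\varsigma}\bc_2\bigr),\qquad Q_k^S=W_{q_k^S}(\cdot-y_k^\infty),\qquad\vec U^S=\sum_k[Q_k^S]_k.
\]
Let $\cR_k^S$ be the rescaling associated with $Q_k^S$. Given a vector $\bc_1$ with $|\bc_1|\leq2$, Lemma \ref{le:lin} provides unique pairs $\vec{\mathsf Y}_k$ such that $\cR_k^S\vec{\mathsf Y}_k\in\cY^-$ and $(\xi^+(\cR_k^S\vec{\mathsf Y}_k))_k=\Theta(S)\bc_1$. We consider the solution with
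\[
\vec u(S)=\vec U^S+\sum_k\vec{\mathsf Y}_k.
\]
On bounded sets, $\cR_k^S(\vec u(S)-[Q_k^S]_k)$ is $O(\Theta)$. So the parameters $\bn_k$, $\log|q_k|$ and $y_k/\lambda$ of $P_k(S)$ differ from those of $Q_k^S$ by $O(\Theta)$, and $\cR_k^S[P_k-Q_k^S]$ is within $o(\Theta)$ of $\cZ$. It follows that
\begin{equation}\label{eq:S}
\cN\lesssim\Theta,\qquad\xi^+=\Theta(\bc_1+o(1)),\qquad\xi^-=o(\Theta)\qquad\mbox{at $t=S$}.
\end{equation}
In \S\S\ref{s:high}--\ref{s:three}, we assume that this solution satisfies \eqref{eq:BS} on an interval $[T^*,S]$, and we work on that interval.

\subsection{Parameters in dimensions $d\geq5$}\label{s:high}

\begin{lemma}\label{le:high}
If $d=5,6$, then $\bn_k=O_*(t^{4-d})=o(a)$. If $d\geq7$, then $\sa_k=o(\Theta)$.
\end{lemma}

\begin{proof}
For $d=5,6$, we integrate the bound $|\dot\bn_k|\lesssim_*\Theta=t^{3-d}$ from $S$.

Let $d\geq7$, so that $p<2$ and $\Theta^p=t^{-2}\Theta$. Let $\sfs=N(Q_k,e_k)$. Then $D(\bar D\vec e_k)=-Le_k+\sfs$, and $L((b\cdot z)\psi)=-2b\cdot\nabla\psi$ for $\psi\in\ker L$. So the components \eqref{eq:ab} of $\sfb_k$ and $\sa_k$ satisfy
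\begin{equation}\label{eq:dab}
\dot\sfb_\psi=\langle\sfs,\psi\rangle,\qquad\dot\sa_\psi=\sfb_\psi+\langle\sfs,(b\cdot z)\psi\rangle.
\end{equation}
Since $p<2$, we have $|\sfs|\lesssim|e_k|^p\min(1,|e_k/Q_k|^{2-p})$. By unique continuation, the zero set of $Q_k$ has measure zero \cite{FG}. Moreover, $\|e_k\|_{L^{p+1}(B_k)}\lesssim_*\Theta\to0$. By H\"older's inequality and dominated convergence in measure,
\[
\int_{B_k}|\sfs|(1+\rho_k)|\psi|\lesssim_*\Theta^p\,\bigl\|(1+\rho_k)\psi\min(1,|e_k/Q_k|^{2-p})\bigr\|_{L^{p+1}(B_k)}=o(\Theta^p).
\]
Outside $B_k$, we use $|\sfs|\lesssim|\ep|^p+\sum_{m\neq k}|Q_m|^p$. For $j=0,1$, the integral of $|\sfs|\rho_k^j|\psi|$ over this region is $o(\Theta^p)+O(t^j\Theta^2)$. Therefore
\[
\dot\sfb_k=o(t^{-2}\Theta),\qquad\dot\sa_k=\sfb_k+o(t^{-1}\Theta).
\]
Along the linearized flow, \eqref{eq:dab} holds with $\sfs=0$, so $\sfb$ is constant and $\sa$ is affine in time. Elements of $\cY^-$ decay exponentially under this flow, so both forms vanish on $\cY^-$. The pairs $\vec{\mathsf Y}_m$ with $m\neq k$ contribute $O(\Theta S^{3-d})$. With Lemma \ref{le:mod}, this gives $\sfb_k(S)=o(\Theta/S)$ and $\sa_k(S)=o(\Theta)$. Two integrations conclude the proof.
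\end{proof}

\subsection{Centers in dimensions $3$ and $4$}

\begin{lemma}\label{le:y}
If $d=3$, then $|y_k|\lesssim\lambda$. If $d=4$, then $|y_k-y_k^\infty|\lesssim t^{-2/3}$.
\end{lemma}

\begin{proof}
Let $\mathfrak e=\frac12|\nabla_{t,x}u|^2-F(u)$ and $\mathfrak p=-\partial_tu\nabla u$ be the energy and momentum densities, and
\[
\Pi=\int\chi_k(\mathfrak p-\ell_k\mathfrak e),\qquad\mathbf X=\int\chi_kz_k\mathfrak e.
\]
For $T_0$ large, $C_0\Theta\leq\delta$. Hence $\|\vec e_k\|_{B_k}\lesssim\delta$, and $\vec u$ has size $O(\delta)$ on the support of $\nabla_{t,x}\chi_k$. The local conservation laws give
\begin{equation}\label{eq:Pi}
|\dot\Pi|\lesssim\delta^2/t,\qquad|\dot{\mathbf X}|\lesssim|\Pi|+\delta^2.
\end{equation}

We claim that $|\Pi(S)|\lesssim\delta^2$. To see this, expand $\Pi(S)$ at $[Q_k^S]_k$. For an exact soliton $\int(\mathfrak p-\ell_k\mathfrak e)=0$, so the term of order zero is $O(\delta^2)$. The terms of order at least two are $O(\delta^2)$ as well. The differentials of energy and momentum at the soliton are conserved by the linearized flow, so they vanish on $\cY^-$. Thus the terms linear in the $\vec{\mathsf Y}_m$ are exponentially small. Finally, the term linear in $\vec U^S-[Q_k^S]_k$ is bounded by
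\[
C\int_{B_k}\Bigl(\frac ht|\nabla Q_k^S|+h\omega_k^p\Bigr)\lesssim\delta^2.
\]
Here, for $d=3$, the even part of $(\nabla V,V_1)$ in Lemma \ref{le:U} does not contribute, since $\nabla Q_k^S$ is odd. The claim is proved, and \eqref{eq:Pi} gives $|\dot{\mathbf X}|\lesssim\delta^2$ on $[T^*,S]$.

Next, expand $\mathbf X(t)$ at $[P_k]_k$, whose energy density is even about $y_k$ and has integral $\gamma_k\cJ(W)>0$. We get
\[
|\mathbf X-\gamma_k\cJ(W)y_k|\lesssim\delta\|\rho_k\nabla P_k\|_{L^2(B_k)}+\delta\|\rho_kf(P_k)\|_{L^{(p+1)/p}}+t\delta^2.
\]
The right-hand side and $\int_t^{+\infty}\delta^2$ are both $O(\lambda)$ if $d=3$, and $O(t^{-2/3})$ if $d=4$. Since $|y_k(S)-y_k^\infty|\lesssim\lambda(S)\Theta(S)$, the lemma follows.
\end{proof}

\subsection{Scales in dimension $4$}

\begin{lemma}\label{le:four}
Let $d=4$. There is a corrected parameter $\hat q\in\RR^K$, which is $C^1$ in time and depends continuously on $(t,\vec u(t))$, such that
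\[
|\hat q-q|\lesssim_*\frac\lambda{\log t},\qquad t\log t\,\frac{d\hat q}{dt}=-\bA\hat q+O_*\Bigl(\frac{\lambda\log\log t}{\sqrt{\log t}}\Bigr).
\]
\end{lemma}

\begin{proof}
In this proof, all constants may depend on $C_0$. Fix $k$. Let $L=-\Delta_z-f'(P_k)$, $\varrho=\lambda+|z-y_k|$ and
\[
\psi=(\partial_qW_q)|_{q=q_k}(\cdot-y_k),\qquad\Psi=\chi_k\psi,\qquad\hat\Psi=\bigl(b\cdot(z-y_k)\bigr)\Psi.
\]
We have $L\psi=0$, $|\nabla^j\psi|\lesssim\varrho^{-2-j}$ and $\psi\sim8|z|^{-2}$ at infinity. From the formula for $W_q$,
\begin{equation}\label{eq:c4}
\langle f'(P_k),\psi\rangle=32\pi^2,\qquad\langle\psi,\Psi\rangle=128\pi^2\log t+O(\log\log t),\qquad\langle\partial_i\partial_jP_k,\psi\rangle=0.
\end{equation}
The last identity holds because $\int\partial_iW_q\partial_jW_q\,dz$ does not depend on $q$. It is also valid for $d=3$. By analogy with \eqref{eq:ab}, set
\[
\sfb=\langle\bar D\vec\ep,\Psi\rangle,\qquad\sa=\langle\ep,\Psi\rangle+\langle\bar D\vec\ep,\hat\Psi\rangle.
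\]
Then $|\sfb|\lesssim\Theta\sqrt{\log t}=\lambda/t$ and $|\sa|\lesssim t\Theta\leq\lambda$.

Let $\dot P_m$ denote the derivative of $P_m$ through its parameters. The equation of $\vec\ep$ reads
\[
D\ep=\bar D\vec\ep+2b\cdot\nabla_z\ep-\sum_m\dot P_m,\qquad D(\bar D\vec\ep)=-L\ep+\sfs+\sum_m(\ell_k+\ell_m)\cdot\nabla_x\dot P_m,
\]
where $\sfs=f'(P_k)\Sigma_k+N(P_k,\Sigma_k+\ep)-\sum_{m\neq k}f(P_m)$. We sort the terms of $\dot\sfb$ and $\dot\sa$ into four groups.

\emph{Terms linear in $\vec\ep$.} By Lemma \ref{le:mod}, $|\dot\psi|\lesssim\Theta\varrho^{-3}$. Also $|L\Psi|\lesssim t^{-4}\UN_{B_k}$. Therefore
\[
\|\dot\Psi\|_{L^2}+\|L\Psi\|_{L^{4/3}}\lesssim t^{-1},\qquad\|\dot\Psi\|_{L^{4/3}}+\|D\hat\Psi\|_{L^2}+\|L\hat\Psi+2b\cdot\nabla_z\Psi\|_{L^{4/3}}\lesssim1.
\]
These terms contribute $O(\Theta/t)$ to $\dot\sfb$ and $\sfb+O(\Theta)$ to $\dot\sa$.

\emph{Terms with $\dot P_m$, $m\neq k$.} On $B_k$, $|\dot P_m|+t|\nabla\dot P_m|\lesssim\Theta t^{-2}$. The contributions are $O(\Theta/t)$ and $O(\Theta)$.

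\emph{Terms with $\dot P_k=\dot q_k\psi-\dot y_k\cdot\nabla P_k$.} We integrate by parts and use $|\nabla^jP_k|\lesssim\lambda\varrho^{-2-j}$ and \eqref{eq:c4}. This gives
\[
2\langle b\cdot\nabla_z\dot P_k,\Psi\rangle=O(\Theta/t),\qquad-\langle\dot P_k,\Psi\rangle+2\langle b\cdot\nabla_z\dot P_k,\hat\Psi\rangle=-\gamma_k^2\dot q_k\langle\psi,\Psi\rangle+O(\Theta).
\]

\emph{Terms with $\sfs$.} On $B_k$, $|\sfs-f'(P_k)\Sigma_k|\lesssim\omega_k(h^2+\ep^2)+|\ep|^3$. Moreover, $\|\Psi\|_{L^4}\lesssim\lambda^{-1}$ and $\Theta^2/\lambda\leq\Theta/t$. By \eqref{eq:hk} and \eqref{eq:c4}, we obtain $\langle\sfs,\Psi\rangle=32\pi^2h_k(t,q)+O(\Theta/t)$ and $\langle\sfs,\hat\Psi\rangle=O(\Theta)$.

Adding these contributions, and writing $\mathsf c_k=128\pi^2\gamma_k^2$, we find
\[
\dot\sfb=\mathsf c_kt^{-2}(\bA q)_k+O(\Theta/t),\qquad\dot\sa=\sfb-\mathsf c_k\dot q_k\log t+O(\Theta\log\log t).
\]
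Define $\hat q_k=q_k+(\sa-t\sfb)/(\mathsf c_k\log t)$. Then $|\hat q-q|\lesssim\lambda/\log t$ and
\[
\frac{d\hat q_k}{dt}=-\frac{(\bA q)_k}{t\log t}+O\Bigl(\frac{\Theta\log\log t}{\log t}+\frac\lambda{t\log^2t}\Bigr).
\]
Since $t\Theta=\lambda/\sqrt{\log t}$, this proves the lemma.
\end{proof}

\subsection{Scales in dimension $3$}\label{s:three}
Here the scales obey an equation with advanced argument. Let $\tilde q_k(t)=q_k(t)-\bar q_k(t/\gamma_k)$.

\begin{lemma}\label{le:three}
Let $d=3$. For $T_0$ large, $|\tilde q_k(t)|<q_k^\infty(t/\gamma_k)^{-\nu-1/2}$ on $[T^*,S]$.
\end{lemma}

\begin{proof}
Fix $k$, $t_0\in[T^*,S]$ and a small $\eta>0$. Let $\tau_0=t_0/\gamma_k$ and $\varrho=\lambda+\rho_k$. Constants may depend on $C_0$ and, unless stated otherwise, on $\eta$. Recall that $h=t^{-\nu-1}=\Theta$ and $\delta=t^{-\nu-1/2}$. We use the symplectic form
\[
\{\vec v,\vec\Psi\}=\int(v_1\Psi-v\Psi_1),\qquad\mbox{for which}\quad\{\vec v,[g]_k\}=\int(\bar D\vec v)g.
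\]

\emph{Step 1. The test function.} Let $\phi_\eta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1-2\eta]$ and to $1$ on $[1-\eta,+\infty)$, with $\phi_\eta'\leq2/\eta$. For $t\geq t_0$, set
\[
\phi=\phi_\eta\Bigl(\frac{\tau_k-\rho_k}{\tau_0}\Bigr),\qquad\Gamma=\frac{\sqrt3}{\rho_k},\qquad\Psi^0=(\phi-1)\Gamma.
\]
The function $\Psi^0$ is a smooth free wave, supported in $\{\rho_k\geq\eta t/(2\gamma_k)\}$. The function $\phi$ is supported in $\{\rho_k\leq C(t-t_0+\eta t_0)\}$, with $C$ independent of $\eta$. Define
\[
\psi=(\partial_qW_q)|_{q=q_k}(\cdot-y_k),\qquad\vec\Psi=[\psi]_k+(\Psi^0,\partial_t\Psi^0).
\]
For $j=0,1$, we have $|\nabla^j\psi|\lesssim\varrho^{-1-j}$, and $|\nabla^j(\psi-\Gamma)|\lesssim\lambda\varrho^{-2-j}$ for $\rho_k\geq\lambda$. Thus $|\Psi|\lesssim\varrho^{-1}$, $\|\Psi\|_{L^2}\lesssim t^{1/2}$ and $\Psi_1\in L^{6/5}$. By Lemma \ref{le:mod}, $|\dot\psi|\lesssim\Theta\varrho^{-2}$.

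Write $z=\rho\hat z$ with $|\hat z|=1$. Then $\tau-\rho=t/\gamma-\rho(1+\ell\cdot\hat z)$, and its time derivative at fixed $x$ is $\gamma(1+\ell\cdot\hat z)$. Integrating first in $\rho$, we find
\begin{equation}\label{eq:12}
\partial_t\phi\geq0,\qquad\int\Gamma^2\partial_t\phi=12\pi.
\end{equation}

\emph{Step 2. An identity.} We claim that $\cI=\{\vec e_k,\vec\Psi\}$ satisfies, on $[t_0,S]$,
\begin{equation}\label{eq:I}
\dot\cI=12\pi\Bigl(\dot q_k+\sum_{m\neq k}\frac{\phi_mq_m}{t\sinh\theta_{km}}\Bigr)+o(t_0^{-\frac12})\,h(t),\qquad\phi_m=\phi_\eta\Bigl(\frac{e^{-\theta_{km}}t}{\gamma_m\tau_0}\Bigr).
\end{equation}
Indeed, by $-\Delta_z\psi=f'(P_k)\psi$ and the equations of $u$ and $P_k$,
\[
\dot\cI=-\{[\dot P_k],\vec\Psi\}+\int(\bar D\vec e_k)\dot\psi+\int\bigl(N(P_k,e_k)\Psi+f'(P_k)e_k\Psi^0\bigr).
\]

Consider the first term. The integrand of $\{[\psi],\vec\Psi\}$ vanishes outside the support of $\Psi^0$. On that support it equals $-\Gamma^2\partial_t\phi+O(\lambda\rho^{-4}+\lambda\rho^{-3}\partial_t\phi)$. So \eqref{eq:12} gives $\{[\psi],\vec\Psi\}=-12\pi+O(\delta^2)$. Similarly, using the last identity of \eqref{eq:c4}, $\{[\partial_jP_k],\vec\Psi\}=O(h)$. Since $|\dot q_k|\lesssim\Theta\lambda^{-1/2}$ and $|\dot y_k|\lesssim\Theta$, the first term is $12\pi\dot q_k+O(\Theta h)$.

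In the second term, $\vec\ep$ contributes $O(\Theta^2\lambda^{-1/2})=O(h/t)$. We have $|\bar D\vec\Sigma_k|\lesssim h/\varrho$ on $B_k$, and $|\bar D\vec\Sigma_k|\lesssim\lambda^{1/2}\sum_m\rho_m^{-2}$ elsewhere. So $\vec\Sigma_k$ contributes $O(\Theta h\log t)$.

We split the third term. Outside $\cup_mB_m$, it is $O(\delta^5t^{-1/2})=O(\delta^4h)$ by H\"older's inequality. The same bound holds for $f'(P_k)e_k\Psi^0$ on $B_k$. Next,
\[
\int_{B_k}|N(P_k,e_k)\Psi|\lesssim\int_{B_k}\frac{\omega_k^3(h^2+\ep^2)+|\ep|^5}\varrho\lesssim h^2\lambda^{\frac12}+\Theta^2\lambda^{-\frac12}\lesssim\frac ht.
\]
On $B_m$ with $m\neq k$, the integrand differs from $f(P_m)\Psi$ by $O(t^{-1}(\omega_m^4(h+|\ep|)+|\ep|^5))$, whose integral is $O(\Theta h)$. On this set, $\Psi=\phi\Gamma+O(\lambda t^{-2})$ and $|\nabla(\phi\Gamma)|\lesssim(t_0t)^{-1}$. By \eqref{eq:line}, the value of $\phi\Gamma$ at $x=\ell_mt$ is $\sqrt3\gamma_m\phi_m/(t\sinh\theta_{km})$. Moreover, $\int f(P_m)=4\pi\sqrt3\,q_m/\gamma_m$ and $\int\rho_m|f(P_m)|\lesssim\lambda^{3/2}$. Hence
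\[
\int_{B_m}f(P_m)\Psi=\frac{12\pi\phi_mq_m}{t\sinh\theta_{km}}+O\Bigl(\frac{\lambda h}{t_0}\Bigr),
\]
and \eqref{eq:I} is proved.

\emph{Step 3. Comparison with $U$.} Step 2 also applies to $U$ in place of $u$, with $Q_m$ in place of $P_m$ and $\vec\ep=0$. Denote the corresponding objects by $\bar\psi$, $\bar\Psi$ and $\bar\cI$. The only new term is $\int R\bar\Psi$, which is $O(\delta h)$ by \eqref{eq:R3}. We subtract the two identities and integrate on $[t_0,S]$. Since $|\tilde q_k(S)|\lesssim S^{-\nu}\Theta(S)$, we obtain
\begin{equation}\label{eq:adv}
\tilde q_k(t_0)=\sum_{m\neq k}\int_{t_0}^S\frac{\phi_m\tilde q_m}{t\sinh\theta_{km}}\,dt-\frac1{12\pi}\bigl(\cI-\bar\cI\bigr)\Big|_{t_0}^S+o(t_0^{-\nu-\frac12}).
\end{equation}

\emph{Step 4. Boundary terms.} With $w=u-U$ and $g_k=P_k-Q_k$,
\[
\cI-\bar\cI=\{\vec w-[g_k],\vec\Psi\}+\int\bar D(\vec U-[Q_k])\,(\psi-\bar\psi).
\]
We have $|\psi-\bar\psi|\lesssim\lambda\varrho^{-2}$, $\|\vec U-[Q_k]\|_{B_k}\lesssim\delta$ and $\|\vec U-[Q_k]\|\lesssim1$. So the last integral is $O(\lambda^{1/2}\delta)=o(t^{-\nu-1/2})$.

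At $t=S$, $\vec w=\sum_m\vec{\mathsf Y}_m$ has norm $O(\Theta)$ and is exponentially localized at scale $\lambda$. Since $|\Psi|+\lambda|\Psi_1|\lesssim\lambda^{-1}$, we get $\{\vec w,\vec\Psi\}=O(\Theta\lambda^{1/2})$. By \S\ref{s:data}, $|g_k|+\varrho|\nabla g_k|\lesssim\Theta\omega_k$ at that time. With \eqref{eq:12}, this gives $\{[g_k],\vec\Psi\}=O(\Theta\lambda^{1/2}\log S)$. Both quantities are $o(S^{-\nu-1/2})$.

At $t=t_0$, with constants independent of $\eta$ once $t_0$ is large,
\[
|\Psi|+\varrho|\Psi_1|\lesssim\varrho^{-1}\UN_{\rho_k\leq C\eta t_0}+\lambda\varrho^{-2}.
\]
For $\eta$ small, the norm of $\vec\Psi$ in $L^2\times L^{6/5}$ is thus $O(\sqrt{\eta t_0})$ on $B_k$ and $O(\lambda^{1/2}\delta)$ outside $B_k$. By \eqref{eq:w} and \eqref{eq:g}, $\vec w-[g_k]$ is $O(\Theta)$ on $B_k$ and is bounded in $\cE$. Altogether, the last two terms of \eqref{eq:adv} are at most $(C_*\sqrt\eta+o(1))\tau_0^{-\nu-1/2}$, where $C_*$ does not depend on $\eta$.

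\emph{Step 5. Conclusion.} We have $\phi_m=0$ unless $t/\gamma_m\geq(1-2\eta)e^{\theta_{km}}\tau_0$. By \eqref{eq:BS} and \eqref{eq:nu}, the sum in \eqref{eq:adv} is bounded by
\[
\sum_{m\neq k}\frac{q_m^\infty}{\sinh\theta_{km}}\,\frac{\bigl((1-2\eta)e^{\theta_{km}}\tau_0\bigr)^{-\nu-\frac12}}{\nu+\frac12}\leq\frac\nu{\nu+\frac12}(1-2\eta)^{-\nu-\frac12}\,q_k^\infty\tau_0^{-\nu-\frac12}.
\]
Since $\nu/(\nu+\frac12)<1$, it suffices to take $\eta$ small and then $T_0$ large.
\end{proof}

\subsection{Closing the bootstrap estimates}
We use the Cauchy theory of \cite{KM} for $d\leq5$ and of \cite{BCLPZ} for $d\geq6$, in the following form. For every $A>0$ there is $\eta_A>0$ with this property. If the data have norm at most $A$ and their free evolution has norm at most $\eta_A$ in $L^{2(d+1)/(d-2)}(I\times\RR^d)$, then the solution exists on $I$, its Strichartz norms are bounded in terms of $A$, and it depends continuously on the data.

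Under \eqref{eq:BS}, for $t$ in a bounded interval, $\vec u(t)$ lies within $C_0\Theta(T_0)$ of a compact subset of $\cE$ which does not depend on $S$. For $T_0$ large, the solution therefore extends by a uniform time from each such $t$, with uniform Strichartz bounds.

\begin{proposition}\label{pr:unif}
There exist $C_0$ and $T_0$ such that, for every $S>T_0$, one of the solutions of \S\ref{s:data} satisfies \eqref{eq:BS} on $[T_0,S]$.
\end{proposition}

\begin{proof}
If $d=4$, let $\br=(\log t)^\varsigma(\hat q/\lambda-q^\infty)$, and let $\br^\pm$ be its components in $\mathbb E^\pm$. By Lemma \ref{le:four} and $\varsigma<\frac12$,
\begin{equation}\label{eq:r}
t\log t\,\dot\br=(\nu+\varsigma-\bA)\br+o(1),\qquad\br(S)=\bc_2+o(1).
\end{equation}
If $d\neq4$, the variables $\br$ and $\bc_2$ are omitted. Set $\bc=(\bc_1,\bc_2)$ and $\bx=(\xi^+/\Theta,\br^+)$, and measure such pairs by the maximum of the two Euclidean norms. By \eqref{eq:S} and \eqref{eq:r}, $\bx(S)=\bc+o(1)$.

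If $|\bx(S)|>1$, put $T^*=S$. Otherwise, let $T^*$ be the infimum of the times $t\in[T_0,S]$ such that \eqref{eq:BS} and $|\br^\pm|\leq1$ hold on $[t,S]$. In the second case, we show that all these inequalities are strict on $[T^*,S]$, except possibly $|\bx|\leq1$.

\emph{The remainder.} Let $t_0\in[T^*,S]$. If $d\neq4$, Proposition \ref{pr:en} with $t_1=S$ and \eqref{eq:S} give $\cN(t_0)\lesssim\Theta(t_0)$. If $d=4$, take $t_1=\min(S,t_0\log t_0)$. By Lemma \ref{le:four}, $|q(t)-q(t_0)|\lesssim_*\lambda\log\log t/\log t$ on $[t_0,t_1]$, so Proposition \ref{pr:en} applies. If $t_1=S$, we conclude as before. Otherwise,
\[
\cN(t_0)^2\lesssim\bigl(C_0^2(\log t_0)^{\kappa-2}+1\bigr)\Theta(t_0)^2\lesssim\Theta(t_0)^2,
\]
because $\kappa<2$. We now fix $C_0$ larger than the constants in these bounds, in \eqref{eq:S} and in Lemma \ref{le:y}.

\emph{The parameters.} Their bounds are strictly improved by Lemmas \ref{le:high}, \ref{le:y} and \ref{le:three}. The bound on $q$ for $d=4$ is strictly improved by $|\br|\leq\sqrt2$ and Lemma \ref{le:four}.

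\emph{The modes.} By \eqref{eq:xi}, \eqref{eq:r} and $\lambda|\dot\Theta|=o(\Theta)$, each of the functions $|\xi^-|/\Theta$ and $|\br^-|$ has a positive derivative whenever it equals $1$. Both are $o(1)$ at $t=S$, so they are less than $1$ on $[T^*,S]$. In the same way, each of $|\xi^+|/\Theta$ and $|\br^+|$ has a negative derivative whenever it equals $1$.

Suppose that $T^*>T_0$ for all $\bc$ with $|\bc|\leq2$. Then $|\bx(T^*)|\geq1$ for all such $\bc$. By the last observation, $|\bx|<1$ on $(T^*,S]$ and $|\bx|>1$ just before $T^*$. By continuity of the flow, $T^*$ and $\bx(T^*)$ are therefore continuous functions of $\bc$. For $|\bc|=2$, we have $T^*=S$ and $|\bx(T^*)-\bc|<1$. So the map $\bc\mapsto\bx(T^*)$ has degree one with respect to the origin, and yet it does not vanish. This is a contradiction.
\end{proof}

\subsection{End of the proof of Theorems \ref{th:1}, \ref{th:2} and \ref{th:3}}
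Let $S_n\to+\infty$, and let $u_n$ be given by Proposition \ref{pr:unif} on $[T_0,S_n]$. On each bounded interval, the $u_n$ are bounded in the energy and Strichartz norms, and their parameters are uniformly Lipschitz by Lemma \ref{le:mod}. By Ascoli's theorem, there is a subsequence along which the parameters converge locally uniformly, $u_n\to u$ in $L^2_{\rm loc}$, and $\vec u_n(t)\rightharpoonup\vec u(t)$ in $\cE$ for every $t\geq T_0$.

The limit $u$ solves \eqref{eq:NW} in the sense of distributions, and its energy and Strichartz norms are finite on bounded intervals. By Duhamel's formula, it is a solution in the sense of the Cauchy theory on $[T_0,+\infty)$. By weak lower semicontinuity of the norm, the limiting profiles $P_k(t)$ satisfy
\[
\Bigl\|\vec u(t)-\sum_k[P_k(t)]_k-\UN_{d=3}\vec V(t)\Bigr\|\leq C_0\Theta(t),
\]
and the bounds on the parameters pass to the limit.

For $d\geq7$, this is Theorem \ref{th:1}. For $d=5,6$, we add the bound $|\bn_k|\lesssim t^{4-d}$ of Lemma \ref{le:high} and use \eqref{eq:Qn}. For $d=4$, the bounds on $q$ and $y_k$ in \eqref{eq:BS} give Theorem \ref{th:2}, since $\varsigma>\frac13$. For $d=3$, we have $\|\vec V\|\lesssim\delta$, $|q_k/\bar q_k(t/\gamma_k)-1|\lesssim t^{-1/2}$ and $|y_k|\leq C_0t^{-2\nu}$, which gives Theorem \ref{th:3}.\qed

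\begin{thebibliography}{99}
\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c and X. Zhang, Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions. Comm. Partial Differential Equations 38 (2013).
\bibitem{CM} R. C\^ote and Y. Martel, Multi-travelling waves for the nonlinear Klein-Gordon equation. Trans. Amer. Math. Soc. 370 (2018).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. Rev. Mat. Iberoam. 27 (2011).
\bibitem{FG} D. G. de Figueiredo and J.-P. Gossez, Strict monotonicity of eigenvalues and unique continuation. Comm. Partial Differential Equations 17 (1992).
\bibitem{Di} W. Ding, On a conformally invariant elliptic equation on $\RR^n$. Comm. Math. Phys. 107 (1986).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property. Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016).
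\bibitem{GJZ} J. Gu, J. Jendrej and L. Zhao, Construction of multi-bubble solutions for the energy-critical wave equation in dimension four. arXiv:2606.04449.
\bibitem{Je} J. Jendrej, Construction of two-bubble solutions for energy-critical wave equations. Amer. J. Math. 141 (2019).
\bibitem{JM} J. Jendrej and Y. Martel, Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5. J. Math. Pures Appl. 139 (2020).
\bibitem{Ka1} I. Kadar, Construction of multi-soliton solutions for the energy critical wave equation in dimension 3. arXiv:2409.05267.
\bibitem{Ka2} I. Kadar, Smooth finite time singularity formation without quantization. arXiv:2603.14985.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation. Acta Math. 201 (2008).
\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations. Amer. J. Math. 127 (2005).
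\bibitem{MM1} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5. Arch. Ration. Mech. Anal. 222 (2016).
\bibitem{MM2} Y. Martel and F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation. Invent. Math. 214 (2018).
\bibitem{MM3} Y. Martel and F. Merle, Existence of multi-solitons with any parameters for the 5D energy critical wave equation. arXiv:2510.19609.
\bibitem{MM4} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation. arXiv:2609.09967.
\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. Comm. Math. Phys. 129 (1990).
\bibitem{MW} M. Musso and J. Wei, Nondegeneracy of nodal solutions to the critical Yamabe problem. Comm. Math. Phys. 340 (2015).
\bibitem{RS} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS. J. Amer. Math. Soc. 24 (2011).
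\bibitem{Re} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent. J. Funct. Anal. 89 (1990).
\bibitem{Tr} N. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds. Ann. Scuola Norm. Sup. Pisa 22 (1968).
\bibitem{Yu1} X. Yuan, On multi-solitons for the energy-critical wave equation in dimension 5. arXiv:1809.05414.
\bibitem{Yu2} X. Yuan, Construction of excited multi-solitons for the 5D energy-critical wave equation. arXiv:2005.11496.
\bibitem{Yu3} X. Yuan, Construction of excited multi-solitons for the focusing 4D cubic wave equation. arXiv:2103.04168.
\end{thebibliography}

\end{document}
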